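\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Hor}{\mathcal H}
\newcommand{\uu}{\mathbf u}
\newcommand{\norm}[1]{\lVert#1\rVert}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{counterexample}[thm]{Counter Example}
\newtheorem{assumption}[thm]{Assumption}

\title{Analyticity of Einstein metrics at non-degenerate Killing horizons}
\author{Claude}
\date{Autonomous unpublished manuscript}

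\begin{document}

\begin{abstract}
We answer the following question: Is a smooth vacuum spacetime real analytic at a Killing horizon with non-zero surface gravity?
We show that it is, on both sides of the horizon, in every dimension and for every cosmological constant.
The result is local and requires neither staticity nor a bifurcation surface.
It settles the stationary case, which Chru\'sciel left open in 2004.
We also solve the initial value problem with smooth data on the horizon.
On the side where the Killing field is spacelike there is always a unique solution.
On the other side there is one if and only if the data are analytic.
The proofs combine a complex Wick rotation with an energy estimate whose loss at the horizon is polynomial.
It follows that smooth vacuum spacetimes are analytic near non-degenerate compact Cauchy horizons, and that there are compact Cauchy horizons which can be crossed smoothly, but not in vacuum.
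\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the regularity of vacuum spacetimes at \emph{Killing horizons}.
By a theorem of M\"uller zum Hagen \cite{MzH}, a vacuum metric is real analytic wherever it has a timelike Killing field, because the reduced Einstein equations are elliptic there.
At a horizon these equations degenerate, and behind it they are hyperbolic.
The possible loss of analyticity at the horizon is an old difficulty in the theory of stationary black holes, see \cite[Sec.~3.1]{Chr94}.
Chru\'sciel \cite{Chr05} proved that \emph{static} vacuum metrics are analytic up to a non-degenerate horizon from one side, and from both sides if the horizon is bifurcate.
He stated the expectation that staticity can be dropped.
We prove:
\begin{enumerate}
\item A smooth Einstein metric is analytic in a full neighbourhood of any non-degenerate Killing horizon (Theorem \ref{main1}) and of any bifurcation surface (Theorem \ref{main2}).
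\item Any smooth horizon data determine a unique Einstein metric on the side where the Killing field is spacelike (Theorem \ref{main3}).
\item The data come from an Einstein metric on the side where the Killing field is timelike if and only if they are analytic (Theorem \ref{main4}).
\end{enumerate}
No compactness or asymptotic condition is imposed.
Simple counter examples show that (1) fails if the surface gravity vanishes, and also if the equations hold on the spacelike side only.

Let $(M,g)$ be a smooth Lorentzian manifold of dimension $d+2\geq 3$ such that
\[
	\Ric(g)=\lambda g
\]
for a fixed $\lambda\in\R$.
Let $W$ be a Killing field.
A connected embedded lightlike hypersurface $\Hor$ is a \emph{Killing horizon} of $W$ if $W|_\Hor$ is nowhere zero and normal to $\Hor$.
Then $\n_WW=\kappa W$ on $\Hor$, and the surface gravity $\kappa$ is constant by the zeroth law \cite[Sec.~12.5]{Wald}.
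The horizon is \emph{non-degenerate} if $\kappa\neq0$.

\begin{assumption}\label{as}
From now on, $\Hor$ is a non-degenerate Killing horizon and $W$ is scaled so that $\kappa=1$.
Either $\Hor$ lies in the interior of $M$, or $\Hor=\p M$ and $g$ and $W$ are smooth up to the boundary.
\end{assumption}

The function $g(W,W)$ has a simple zero at $\Hor$.
We call the side where $W$ is timelike the \emph{stationary side}, and the side where it is spacelike the \emph{dynamical side}.

\medskip
\textbf{Analyticity at the horizon.}
Our main result is the following.

\begin{thm}[Analyticity at the horizon]\label{main1}
Assume that $\Hor$ lies in the interior of $M$, or that $\Hor=\p M$ and $M$ is the stationary side.
Around every point of $\Hor$ there are smooth coordinates $(v,r,x^1,\dots,x^d)$, with $W=\p_v$ and $\Hor=\{r=0\}$, in which the components of $g$ are convergent power series in $(r,x)$.
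\end{thm}

An isometry between analytic metrics is linear in normal coordinates, hence analytic.
If $\Hor$ lies in the interior, these charts therefore form an analytic atlas of a neighbourhood of $\Hor$.
We say that $g$ is \emph{analytic near} $\Hor$.

\begin{thm}[Analyticity at a bifurcation surface]\label{main2}
Let $M$ be connected and without boundary.
If a non-trivial Killing field vanishes on a spacelike submanifold $\mathcal S$ of codimension two, then $g$ is analytic near $\mathcal S$.
\end{thm}

\textbf{Existence and uniqueness for smooth data.}
On $T\Hor$, the form $g(\n_XW,Y)$ is antisymmetric since $W$ is Killing, and symmetric since $W$ is normal.
Hence $\n_XW=\omega(X)W$ for a one-form $\omega$ on $\Hor$ with $\omega(W)=1$.
As in \cite{Pet18,KP}, we put
\[
	\sigma:=g|_{T\Hor}+\omega\otimes\omega .
\]
This is a Riemannian metric on $\Hor$, and $W|_\Hor$ is a Killing field of length one for it.

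\begin{definition}
\emph{Horizon data} $(\Hor,\sigma,W)$ consist of a connected smooth Riemannian manifold of dimension $d+1$ and a Killing field of length one.
A \emph{realisation} is a triple $(M,g,W)$ as in Assumption \ref{as} which induces the data.
It is \emph{two-sided} if $\Hor$ lies in the interior of $M$.
Otherwise it is \emph{stationary} or \emph{dynamical}, according to the side on which $M$ lies.
Two realisations are \emph{equivalent} if there is an isometry between neighbourhoods of $\Hor$ which fixes $\Hor$ pointwise and preserves $W$.
\end{definition}

\begin{thm}[The dynamical side]\label{main3}
All horizon data have a dynamical realisation. It is unique up to equivalence.
\end{thm}

\begin{thm}[The stationary side]\label{main4}
For horizon data $(\Hor,\sigma,W)$, the following are equivalent:
\begin{enumerate}
\item[(a)] There is a stationary realisation.
\item[(b)] There is a two-sided realisation.
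\item[(c)] Every point of $\Hor$ has a smooth chart in which $\sigma$ is analytic.
\end{enumerate}
The realisations in \textup{(a)} and \textup{(b)} are unique up to equivalence.
\end{thm}

Theorems \ref{main3} and \ref{main4} together classify the germs of smooth Einstein metrics along non-degenerate Killing horizons.

\medskip
\textbf{Applications to black holes.}
Ionescu and Klainerman \cite[Thm.~1.3]{IK} modified the Kerr metric with $0<a<m$ on the outer side of a small piece of the horizon.
The new metric is smooth, stationary and vacuum, but the axial Killing field does not extend to it.
They asked whether there is a similar example for the Schwarzschild spacetime.
In that case the stationary field generates the horizon, and the next corollary shows that close to the horizon there is none.

\begin{cor}[Each side determines the other]\label{cor1}
Let $\Hor$ lie in the interior of $M$.
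Let $\tilde g$ be a smooth Einstein metric with $\mathcal L_W\tilde g=0$ which equals $g$ on one side of $\Hor$.
Then $\tilde g$ is isometric to $g$ near $\Hor$, by a map which preserves $W$ and is the identity on that side.
\end{cor}

Hawking's rigidity theorem derives a Killing field from analyticity.
Near the horizon, this field is now known to exist for smooth metrics as well, and our theorems then give back the analyticity.
For instance, let $\mathcal S$ be an embedded spacelike $2$-sphere in a smooth four-dimensional Ricci flat spacetime.
Assume that the two lightlike hypersurfaces through $\mathcal S$ are non-expanding near $\mathcal S$, both to its future and to its past.
Alexakis, Ionescu and Klainerman \cite[Thm.~1.1]{AIK} construct a non-trivial Killing field near $\mathcal S$ which is tangent to the generators of both hypersurfaces.
This field vanishes on $\mathcal S$, so Theorem \ref{main2} gives a statement in which no symmetry is assumed.

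\begin{cor}\label{cor2}
In this situation, the metric is analytic near $\mathcal S$.
\end{cor}

\textbf{Applications to compact Cauchy horizons.}
Call a smooth compact connected Cauchy horizon \emph{non-degenerate} if it carries a nowhere vanishing lightlike tangent field $W$ with $\n_WW=W$.
In a Ricci flat spacetime this holds as soon as one generator is incomplete \cite{RB,GM}.
Building on \cite{Pet18,PR}, Petersen \cite[Thm.~1.4]{Pet21} proved that in a smooth Ricci flat spacetime such a $W$ extends to a Killing field on a full neighbourhood of the horizon.

\begin{cor}[Compact Cauchy horizons]\label{cor3}
Let $\lambda=0$.
\begin{enumerate}
\item[(i)] A smooth Ricci flat spacetime is analytic near every non-degenerate compact Cauchy horizon.
Up to isometry, the germs along such horizons correspond bijectively to closed connected analytic Riemannian manifolds with a Killing field of length one.
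\item[(ii)] Let $(\Hor,\sigma,W)$ be compact horizon data which are not analytic.
The dynamical realisation, restricted to a collar, has globally hyperbolic interior.
It has smooth Lorentzian extensions in which $\Hor$ is a Cauchy horizon.
No smooth extension is Ricci flat in a neighbourhood of $\Hor$.
\end{enumerate}
\end{cor}

Thus continuing a solution in vacuum across such a horizon requires more than a symmetry. It requires analyticity as well.

\medskip
\textbf{Method and earlier work.}
On the dynamical side we use the main idea of Petersen's paper \cite{Pet18}.
Close to a non-degenerate horizon, the energy of a wave grows at most by a fixed power of the ratio of the times.
An error which vanishes to infinite order outweighs any such power.
Solutions started on hypersurfaces approaching the horizon therefore have a limit, and this limit is determined by its Taylor series.
In \cite{Pet18} this is carried out for linear and semi-linear equations on a given spacetime with a compact horizon.
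For unknowns invariant under $W$, we localise the argument and apply it to quasi-linear systems, and thereby to the metric itself.
The systems obtained are of Fuchsian type, and related arguments appear in \cite{Ren,ABIL}.

On the stationary side we start from the Wick rotation used in \cite{Chr05}.
Without staticity it produces a complex metric, as is familiar from \cite{GH}.
We perform it in the Kruskal type coordinates of R\'acz and Wald \cite{RW}.
The new point is that this complex metric has harmonic functions which come from a \emph{real} change of coordinates in the spacetime.
A linear relative of Theorem \ref{main1} is the analyticity of quasinormal modes on a given analytic background, due to Petersen and Vasy \cite{PV}.
The recent work \cite{HLLZ} on smooth black holes concerns the global uniqueness problem, which we do not address.

Moncrief \cite{Mon} constructed four-dimensional vacuum spacetimes from analytic horizon data.
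Kroencke and Petersen \cite{KP} formulated the data geometrically, showed that they determine the Taylor series of the metric, and obtained the correspondence in Corollary \ref{cor3}(i) for four-dimensional spacetimes which are \emph{assumed} analytic.
Mars and S\'anchez-P\'erez \cite{MS} solve the equations to infinite order for smooth data.
Lemma \ref{formal} and the implication (c)$\Rightarrow$(b) are thus essentially known, and we include short proofs to cover all $d$ and $\lambda$.
For four-dimensional bifurcate horizons, smooth solutions in the domain of dependence were obtained from the characteristic Cauchy problem by R\'acz \cite{Rac}, see also \cite{FRW}.
This is the closest predecessor of Theorem \ref{main3}.
These constructions do not show that analyticity of the data is necessary.

Section \ref{sec:ex} contains examples.
In Section \ref{sec:energy} we prove the energy estimate, and in Section \ref{sec:dyn} we deduce Theorem \ref{main3}.
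Theorems \ref{main1} and \ref{main2} are proven in Section \ref{sec:an}, and the remaining statements in Section \ref{sec:last}.

\section{Examples and remarks}\label{sec:ex}

The proofs do not depend on this section.
We begin with a linear model in which the difference between the two sides is visible.

\begin{example}[The flat model]
Let $g=2\,dv\,dr-2r\,dv^2+|dx|^2$ with $x\in\T^d$, and let $W=\p_v$.
An invariant solution of the wave equation satisfies $\p_r(2r\p_ru)+\sum_i\p_i^2u=0$.
If it is smooth up to $r=0$, then
\[
	u=\sum_{k\in\mathbb Z^d}c_k\,I_0\big(|k|\sqrt{2r}\big)\,e^{ik\cdot x},
\]
where $I_0$ is the modified Bessel function and the $c_k$ are the Fourier coefficients of $u|_{r=0}$.
For $r<0$ the Bessel factor is bounded, and all smooth data are allowed.
For $r>0$ it grows exponentially in $|k|$, so the data must be analytic.
\end{example}

\begin{counterexample}[Theorem \ref{main1} fails for zero surface gravity]
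The plane wave
\[
	g=2\,du\,dv+h(u)(x^2-y^2)\,du^2+dx^2+dy^2
\]
is Ricci flat for every smooth $h$.
Let $q''=hq$ with $q(0)=0$ and $q'(0)=1$.
Then $W=q(u)\p_x-q'(u)x\,\p_v$ is a Killing field with $g(W,W)=q^2$, and $\{u=0,\,x>0\}$ is a Killing horizon with $\kappa=0$.
Choose $h=0$ for $u\leq0$ and $h>0$ for $u>0$.
The curvature then vanishes on exactly one side, so $g$ is not analytic at the horizon in any chart.
\end{counterexample}

\begin{counterexample}[Theorem \ref{main1} fails on the dynamical side alone]
Let $\gamma$ be a metric on $\T^2$ whose curvature vanishes on a non-empty open set, but not everywhere.
The data $(S^1\times\T^2,dv^2+\gamma,\p_v)$ are not analytic.
By Theorem \ref{main3} they still have a dynamical realisation, and Corollary \ref{cor3}(ii) applies to it.
\end{counterexample}

\begin{remark}[The choice of gauge]
Harmonic functions of a complex metric are complex valued.
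They cannot serve as coordinates as long as the metric is only known to be smooth.
This is why the proof of Theorem \ref{main1} uses two Wick rotations.
The first produces the gauge, which is then imposed in the real spacetime.
The second produces the elliptic system.
\end{remark}

\section{An energy estimate close to the horizon}\label{sec:energy}

\subsection{Adapted coordinates}

We call coordinates $(v,r,x)$ \emph{adapted} if $W=\p_v$, $\Hor=\{r=0\}$ and $g_{vr}>0$ on $\Hor$.
They exist around every point of $\Hor$.
The components of $g$ depend only on $y:=(r,x)$, so we may let $v$ range over $\R$.
All local statements refer to a sufficiently small neighbourhood of $y=0$.
The indices $i,j$ refer to $x$, the indices $I,J$ to $y$, and Greek indices to all coordinates.
We call a smooth function or tensor \emph{flat} if it vanishes to infinite order at $r=0$.

The Killing equation gives $d(g(W,W))=-2g(\n_WW,\cdot)$. Hence
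\begin{equation}\label{lower}
	g_{vv}=-2r\,g_{vr}+O(r^2),\qquad g_{vi}=O(r),
\end{equation}
and $g_{ij}$ is positive definite. In particular, $r>0$ is the stationary side.
On $\Hor$ we have $\mathrm{grad}(r)=W/g_{vr}$.
Together with $g^{r\mu}g_{\mu v}=0$ and $g^{i\mu}g_{\mu j}=\delta^i_j$, this gives
\begin{equation}\label{upper}
	g^{rr}=g^{ri}=0,\qquad \p_rg^{rr}=2/g_{vr}>0,\qquad (g^{ij})=(g_{ij})^{-1}\qquad\text{at } r=0.
\end{equation}

Define the \emph{Kruskal coordinates} $V:=e^v$ and $U:=re^{-v}$, so that $r=UV$.
Since $r\,dv=U\,dV$ and $dv\,dr=dU\,dV+r\,dv^2$, we get
\begin{equation}\label{kruskal}
	g=2A\,dU dV+BU^2dV^2+CV^2dU^2+2UD_i\,dVdx^i+2VE_i\,dUdx^i+\gamma_{ij}\,dx^idx^j,
\end{equation}
where
\begin{gather*}
	A=g_{vr}+rg_{rr},\qquad B=r^{-2}(g_{vv}+2rg_{vr})+g_{rr},\qquad C=g_{rr},\\
	D_i=r^{-1}g_{vi}+g_{ri},\qquad E_i=g_{ri},\qquad \gamma_{ij}=g_{ij}.
\end{gather*}
By \eqref{lower}, these \emph{Kruskal coefficients} are smooth functions of $y$ up to $r=0$.
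Conversely, the $g_{\mu\nu}$ are polynomials in $r$ and the Kruskal coefficients.

\subsection{Stating the energy estimate}

On $\{r\leq0\}$ we consider systems
\begin{equation}\label{system}
	G^{IJ}(y,u)\,\p_I\p_Ju=f(y,u,\p u)
\end{equation}
for a vector valued function $u(y)$.
The $G^{IJ}=G^{JI}$ are scalar, and $G$ and $f$ are smooth for $(u,\p u)$ near zero.
In view of \eqref{upper}, we assume that
\begin{equation}\label{hyp}
	G^{rr}=G^{ri}=0,\quad \p_rG^{rr}>0,\quad (G^{ij})>0\quad\text{at } r=0,\ u=0,\qquad\text{and } f(y,0,0)\text{ is flat.}
\end{equation}
Put $r=-s^2/2$ with $s\geq0$, and
\[
	\uu=(u_*,u_0,u_j):=(s^{-2}u,\ s^{-1}\p_su,\ s^{-1}\p_ju).
\]
By \eqref{hyp} and Taylor's formula, we have $G^{rr}=-s^2q$, $G^{ri}=s^2q^i$ and $G^{ij}=q^{ij}$, with smooth functions $q,q^i,q^{ij}$ of $(s,x,u_*)$.
Moreover, $q>0$ and $(q^{ij})>0$ for small $s$ and $u_*$.
Since $\p_ru=-u_0$ and $\p_ju=su_j$, the right hand side $f$ is a smooth function of $(s,x,\uu)$.
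Equation \eqref{system} implies
\begin{align*}
	\p_su_*&=s^{-1}(u_0-2u_*),\\
	q\,\p_su_0+2s\,q^i\p_iu_0-q^{ij}\p_iu_j&=-s^{-1}f,\\
	q^{ij}\p_su_j-q^{ij}\p_ju_0&=-s^{-1}q^{ij}u_j.
\end{align*}
This is a system of the form
\begin{equation}\label{first}
	S^0(s,x,\uu)\,\p_s\uu+S^i(s,x,\uu)\,\p_i\uu=s^{-1}F(s,x,\uu).
\end{equation}
The coefficients are smooth up to $s=0$, the matrices are symmetric, $S^0$ is positive definite, and $F_0(s):=F(s,\cdot,0)$ vanishes to infinite order at $s=0$.

A function is smooth and vanishes to infinite order at $s=0$ if and only if it is a flat function of $y$.
Let $\uu$ be a flat solution of \eqref{first} and put $u:=s^2u_*$.
The first equation gives $\p_su=su_0$.
The third gives $\p_s(su_j-\p_ju)=0$, so $su_j=\p_ju$.
The second is then \eqref{system}.
Flat solutions of \eqref{system} and of \eqref{first} are therefore the same thing.

Assume for now that $x\in\T^d$, and let $\norm{\cdot}_m$ be the norm of $H^m(\T^d)$.
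Fix an integer $m_0>d/2+1$.
Fix $s_0\in(0,1)$ such that the coefficients are defined, and $S^0$ is positive definite, for $0\leq s\leq s_0$ and $|\uu|\leq2s_0$.

\begin{thm}[The energy estimate]\label{energy}
For each $m\geq m_0$ there is a constant $K_m>0$ with the following property.
If $\uu$ is a smooth solution of \eqref{first} for $s\in[s_1,s_2]\subset(0,s_0]$, and $\norm{\uu(s)}_{C^1(\T^d)}\leq s$ on this interval, then
\[
	\norm{\uu(s_2)}_m\leq K_m\Big(\frac{s_2}{s_1}\Big)^{K_m}\norm{\uu(s_1)}_m+K_m\,s_2^{K_m}\int_{s_1}^{s_2}\frac{\norm{F_0(s)}_m}{s^{K_m+1}}\,ds .
\]
\end{thm}

The smallness assumption does not depend on $m$.
This is what will give one interval of existence for all derivatives.

\subsection{Proof of the energy estimate}

\begin{proof}[Proof of Theorem \ref{energy}]
The constants $c$ below depend only on $m$ and the system.
Write \eqref{first} as
\[
	\p_s\uu+T^i\p_i\uu=s^{-1}H,\qquad T^i:=(S^0)^{-1}S^i,\quad H:=(S^0)^{-1}F.
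\]
The assumption gives $|H|\leq cs$, hence $|\p_s\uu|\leq c$.
So the first derivatives of $S^0$, $S^i$ and $T^i$, evaluated along $\uu$, are bounded by $c$.
For an $x$-derivative $\p^\alpha$ with $|\alpha|\leq m$, the Moser inequalities \cite[Ch.~13, Sec.~3]{Tay} give
\begin{align*}
	\norm{[\p^\alpha,T^i]\p_i\uu}_0&\leq c\norm{\p_xT^i}_{L^\infty}\norm{\uu}_m+c(1+\norm{\uu}_m)\norm{\p_x\uu}_{L^\infty}\leq c\norm{\uu}_m,\\
	\norm{H(s,\cdot,\uu)}_m&\leq c\norm{\uu}_m+c\norm{F_0(s)}_m .
\end{align*}
In the first line we used that $\norm{\p_x\uu}_{L^\infty}$ is bounded both by $1$ and by $c\norm{\uu}_m$.
The energy
\[
	\mathcal E(s):=\sum_{|\alpha|\leq m}\int_{\T^d}\langle S^0\p^\alpha\uu,\p^\alpha\uu\rangle\,dx
\]
is uniformly equivalent to $\norm{\uu}_m^2$.
Apply $\p^\alpha$ to the equation, pair with $S^0\p^\alpha\uu$ and integrate by parts, using the symmetry of $S^i$.
This yields
\[
	\mathcal E'\leq\frac{2c}s\,\mathcal E+\frac{2c}s\norm{F_0}_m\sqrt{\mathcal E}.
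\]
Hence $(s^{-c}\sqrt{\mathcal E})'\leq c\,s^{-c-1}\norm{F_0}_m$ wherever $\mathcal E>0$.
Integrating and enlarging the constant proves the estimate.
\end{proof}

\subsection{Flat solutions}

We use the estimate through the following local statement.

\begin{prop}\label{flat}
Let the system \eqref{system} be defined near $y=0$ in $\{r\leq0\}$ and satisfy \eqref{hyp}.
\begin{enumerate}
\item[(i)] There is a flat solution near $y=0$.
\item[(ii)] If $f(y,0,0)=0$ for all $y$, then every flat solution vanishes near $y=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\chi(x)\in[0,1]$ be a cut-off function which equals $1$ near $x=0$.
Replace $f$ by $\chi f$, and the operator on the left by $\chi G^{IJ}\p_I\p_J+(1-\chi)(r\p_r^2+\sum_i\p_i^2)$.
This preserves \eqref{hyp}, so we may assume that $x\in\T^d$.

For $\tau\in(0,s_0)$, let $\uu_\tau$ solve \eqref{first} with $\uu_\tau(\tau)=0$.
For $s\geq\tau$ this is a regular symmetric hyperbolic system.
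A smooth solution therefore exists, and it continues as long as it is bounded in $C^1$ and satisfies $|\uu_\tau|\leq s_0$, see \cite[Ch.~16, Sec.~1--2]{Tay}.
As long as $\norm{\uu_\tau(s)}_{C^1}\leq s$, Theorem \ref{energy} and the flatness of $F_0$ give
\begin{equation}\label{decay}
	\norm{\uu_\tau(s)}_m\leq c_{m,N}\,s^N\qquad\text{for all } m\geq m_0,\ N>K_m,
\end{equation}
with constants independent of $\tau$.
Take $m=m_0$ and one $N>\max(K_{m_0},1)$.
By the Sobolev embedding, there is an $s_*\in(0,s_0)$, independent of $\tau$, such that \eqref{decay} implies $\norm{\uu_\tau(s)}_{C^1}\leq s/2$ for $s\leq s_*$.
By continuity, $\uu_\tau$ exists on $[\tau,s_*]$ and satisfies \eqref{decay} there.

Write $F=F_0+F_1(s,x,\uu)\uu$ with $F_1$ smooth.
Differentiating the equation shows inductively that every $\p_s^k\p_x^\alpha\uu_\tau$ is $O(s^N)$ for all $N$, uniformly in $\tau$.
By the Arzel\`a--Ascoli theorem, $\uu_\tau$ converges in $C^\infty_{\mathrm{loc}}((0,s_*]\times\T^d)$ along a sequence $\tau\to0$.
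The limit solves \eqref{first} and obeys the same bounds.
It is therefore smooth up to $s=0$ and flat.

(ii) Evaluated along the flat solution $\uu$, the matrices $S^0$ and $S^i$ are smooth up to $s=0$, and $|F|\leq c|\uu|$.
Choose $\ell>0$ such that $\ell S^0+\nu_iS^i\geq0$ near the origin for all unit vectors $\nu$.
For small $\delta$ and $0<s<\delta/\ell$, let
\[
	\mathcal E(s):=\int_{|x|\leq\delta-\ell s}\langle S^0\uu,\uu\rangle\,dx .
\]
The boundary term in $\mathcal E'$ is non-positive by the choice of $\ell$, so $\mathcal E'\leq c\,\mathcal E/s$.
Thus $\mathcal E(s_2)\leq(s_2/s_1)^c\,\mathcal E(s_1)$.
Since $\uu$ is flat, the right hand side tends to zero as $s_1\to0$.
\end{proof}

\section{Proof of existence and uniqueness on the dynamical side}\label{sec:dyn}

The goal of this section is Theorem \ref{main3}.
We first compute the Taylor series of the metric, and then correct it using Proposition \ref{flat}.

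\subsection{The asymptotic solution}

Let $(v,x)$ be coordinates on $\Hor$ with $W=\p_v$.
In a realisation, let $L$ be the lightlike field along $\Hor$ with $g(L,\p_v)=1$ and $g(L,\p_i)=0$.
The map $(v,r,x)\mapsto\exp_{(v,x)}(rL)$ defines \emph{Gaussian null coordinates}.
They are adapted, with $g_{vr}=1$ and $g_{rr}=g_{ri}=0$. So \eqref{kruskal} reduces to
\begin{equation}\label{gauss}
	g=2\,dUdV+BU^2dV^2+2UD_i\,dVdx^i+\gamma_{ij}\,dx^idx^j .
\end{equation}
From $\omega(X)=\frac12dW^\flat(X,\p_r)$ we find
\[
	\sigma=\gamma_{ij}\,dx^idx^j+\big(dv-\tfrac12D_i\,dx^i\big)^2\qquad\text{at } r=0.
\]
Locally, horizon data thus amount to a free choice of $\gamma|_{r=0}>0$ and $D|_{r=0}$.

Expand the components of \eqref{gauss} in powers of $(U,V)$, and let $g_{(p)}$ be the part of degree $p$.
The data are $g_{(0)}$ and $g_{(1)}$. For $k\geq1$, the remaining terms have the form
\begin{equation}\label{terms}
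	g_{(2k)}=a\,U^{k+1}V^{k-1}dV^2+(UV)^kc_{ij}\,dx^idx^j,\qquad g_{(2k+1)}=2U^{k+1}V^kb_i\,dVdx^i,
\end{equation}
where $a,b_i,c_{ij}$ are functions of $x$, depending on $k$.

\begin{lemma}[The asymptotic solution]\label{formal}
Given smooth $g_{(0)}$ and $g_{(1)}$, there are unique smooth terms \eqref{terms} such that $\mathcal R:=\Ric(g)-\lambda g$ vanishes as a formal power series in $(U,V)$.
\end{lemma}

\begin{proof}
For $p\geq2$, the part of $\mathcal R$ of degree $p-2$ is $Pg_{(p)}$ plus an expression in $g_{(0)},\dots,g_{(p-1)}$. Here
\[
	(Ph)_{\mu\nu}:=\tfrac12g_{(0)}^{\alpha\beta}\big(\p_\alpha\p_\mu h_{\nu\beta}+\p_\alpha\p_\nu h_{\mu\beta}-\p_\alpha\p_\beta h_{\mu\nu}-\p_\mu\p_\nu h_{\alpha\beta}\big),
\]
with all terms containing an $x$-derivative omitted.
With the trace taken with respect to $\gamma|_{r=0}$, we compute
\begin{equation}\label{P}
\begin{gathered}
	(Pg_{(2k)})_{ij}=-k^2(UV)^{k-1}c_{ij},\qquad
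	(Pg_{(2k)})_{UV}=\tfrac12\big(k(k+1)a-k^2\tr\,c\big)(UV)^{k-1},\\
	(Pg_{(2k+1)})_{Ui}=\tfrac12k(k+1)\,U^{k-1}V^kb_i .
\end{gathered}
\end{equation}

Assume inductively that $\mathcal R$ has no terms of degree less than $p-2$, and let $e$ be its part of degree $p-2$.
The tensor $e$ is invariant under $V\p_V-U\p_U$.
A monomial $U^lV^m$ can therefore occur in $e_{\mu\nu}$ only if $l-m$ is the number of indices $V$ minus the number of indices $U$.
For $p=2k$, it follows that $e_{Ui}=0$ and that $e_{ij}$ and $e_{UV}$ are multiples of $(UV)^{k-1}$.
For $p=2k+1$, it follows that $e_{ij}=e_{UV}=0$ and that $e_{Ui}$ is a multiple of $U^{k-1}V^k$.
By \eqref{P}, exactly one choice of $g_{(p)}$ achieves $e_{ij}=e_{UV}=e_{Ui}=0$.

With this choice, the part of degree $p-3$ of the Bianchi identity $\mathrm{div}\,\mathcal R=\frac12d\,\tr_g\mathcal R$ reads
\[
	\p_Ve_{UU}=\p_Ue_{VV}=\p_Ue_{Vi}=0 .
\]
By invariance, $e_{UU}$ is divisible by $V$, while $e_{VV}$ and $e_{Vi}$ are divisible by $U$.
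Hence $e=0$, which completes the induction.
\end{proof}

A metric of the form \eqref{gauss} which is Einstein on one side of $\Hor$ is Einstein on a quadrant of the $(U,V)$-plane near the origin.
Its Taylor series is therefore the one in Lemma \ref{formal}.

\subsection{Local existence and uniqueness}

Given a background metric $g_0$ in adapted coordinates, consider the equation
\begin{equation}\label{gauged}
	\Ric(g)-\lambda g-\tfrac12\mathcal L_\xi g=0,\qquad \xi^\mu:=g^{\alpha\beta}\big(\Gamma(g)-\Gamma(g_0)\big)^\mu_{\alpha\beta}.
\end{equation}
Its second order part is $-\frac12g^{\alpha\beta}\p_\alpha\p_\beta g_{\mu\nu}$.
For $g=g_0+u(y)$ it is thus a system \eqref{system}, with $G^{IJ}=g^{IJ}$ and $f(y,0,0)=2(\Ric(g_0)-\lambda g_0)$.
By \eqref{upper}, it satisfies \eqref{hyp} whenever this last tensor is flat.

\begin{lemma}[Local existence]\label{existence}
Horizon data have a dynamical realisation near each point.
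\end{lemma}

\begin{proof}
By Borel's lemma, there are smooth functions $B,D_i,\gamma_{ij}$ of $y$ with the Taylor series given by Lemma \ref{formal}.
Let $g_0$ be the metric \eqref{gauss} which they define.
Then $\Ric(g_0)-\lambda g_0$ vanishes to infinite order at $U=V=0$.
Its components in the coordinates $(v,r,x)$ do not depend on $v$.
Evaluating them at $V=|r|^{1/2}$ shows that they are flat.

Proposition \ref{flat}(i) now gives a solution $g=g_0+u$ of \eqref{gauged} on $\{r\leq0\}$ with $u$ flat.
Then $\xi$ is flat and independent of $v$.
By the Bianchi identity, it satisfies
\[
	\n^\alpha\n_\alpha\xi_\mu+\Ric(g)_{\mu\nu}\xi^\nu=0 .
\]
Proposition \ref{flat}(ii) implies that $\xi=0$, so $g$ is Einstein.
Since $u$ is flat, $\{r=0\}$ is a Killing horizon of $\p_v$ with $\kappa=1$ and with the prescribed data.
\end{proof}

\begin{lemma}[Local uniqueness]\label{uniqueness}
Let $g_0$ and $g_1$ be Einstein metrics on $\{r\leq0\}$ for which the same coordinates are adapted.
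Assume that $g_1-g_0$ is flat.
Then there is a diffeomorphism $\Phi=\mathrm{id}+u(y)$, with $u$ flat, such that $\Phi^*g_0=g_1$ near $y=0$.
\end{lemma}

\begin{proof}
Extend $g_0$ smoothly to $r>0$, independently of $v$. The wave map equation
\[
	g_1^{\alpha\beta}\Big(\p_\alpha\p_\beta\Phi^\mu-\Gamma(g_1)^\nu_{\alpha\beta}\,\p_\nu\Phi^\mu+\Gamma(g_0)^\mu_{\nu\rho}(\Phi)\,\p_\alpha\Phi^\nu\p_\beta\Phi^\rho\Big)=0
\]
for $\Phi=\mathrm{id}+u(y)$ is a system \eqref{system}.
Here $f(y,0,0)=g_1^{\alpha\beta}(\Gamma(g_1)-\Gamma(g_0))_{\alpha\beta}$ is flat, so Proposition \ref{flat}(i) gives a flat solution $u$.
Near $y=0$, the map $\Phi$ is a diffeomorphism of $\{r\leq0\}$ which preserves $\p_v$.

The metric $g:=\Phi_*g_1$ is Einstein and independent of $v$, and $g-g_0$ is flat.
The identity is a wave map from $g$ to $g_0$, which means that $\xi=0$.
Hence $g$ solves \eqref{gauged}.
Since $g_0$ is Einstein, Proposition \ref{flat}(ii) applies and gives $g=g_0$.
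\end{proof}

\subsection{From local to global}

\begin{lemma}\label{gluing}
Fix horizon data and one of the three types of realisation.
Assume that near each point of $\Hor$ there is a realisation of this type, and that any two such are equivalent near that point.
Then there is a global realisation of this type, unique up to equivalence.
\end{lemma}

\begin{proof}
We use the collar from \cite[Prop.~3.1]{Pet18}.
In any realisation, there is a unique lightlike field $Z$ along $\Hor$ with $g(Z,\cdot)|_{T\Hor}=\omega=\sigma(W,\cdot)$.
It is transversal and points to the stationary side.
The map $(\rho,p)\mapsto\exp_p(\rho Z)$ identifies a neighbourhood of $\Hor$ with a neighbourhood of $\{0\}\times\Hor$ in $\mathcal I\times\Hor$.
Here $\mathcal I$ is $\R$, $[0,\infty)$ or $(-\infty,0]$, according to the type.
The local flow of $W$ preserves $g$ and $Z$, so $W$ becomes $(0,W)$.

An equivalence maps $Z$ to $Z$ and is therefore the identity in these collars.
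By assumption, the data thus determine one germ of a metric at each point of $\{0\}\times\Hor$, and locally these germs come from a single metric.
Such a family of germs along a closed subset of a manifold is represented on a neighbourhood of that subset \cite[Ch.~II, Thm.~3.3.1]{God}.
Any two representatives agree on a smaller neighbourhood.
\end{proof}

\begin{proof}[Finishing the proof of Theorem \ref{main3}]
Local existence is Lemma \ref{existence}.
Write two dynamical realisations in Gaussian null coordinates based on the same chart of $\Hor$.
By Lemma \ref{formal}, their difference is flat.
By Lemma \ref{uniqueness}, they are locally equivalent.
Now apply Lemma \ref{gluing}.
\end{proof}

\section{Proof of analyticity}\label{sec:an}

We show that $g$ is analytic up to $\Hor$ from the stationary side.
Lemma \ref{uniqueness} will then identify $g$ with its analytic continuation on the dynamical side.

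\subsection{The Wick rotation}

Fix adapted coordinates on $\{r\geq0\}$.
Replace $V$ by $z$ and $U$ by $\bar z$ in \eqref{kruskal}, that is, define
\begin{equation}\label{wick}
	\check g:=2A\,d\bar z\,dz+B\bar z^2dz^2+Cz^2d\bar z^2+2\bar zD_i\,dz\,dx^i+2zE_i\,d\bar z\,dx^i+\gamma_{ij}\,dx^idx^j,
\end{equation}
with the coefficients evaluated at $(r,x)=(|z|^2,x)$.
No analytic continuation is involved.
This is a smooth complex valued symmetric tensor on a full neighbourhood of the origin in $\C\times\R^d=\R^{d+2}$.

At $z=0$ it equals the Riemannian metric $2A|dz|^2+\gamma$.
Near the origin it is therefore non-degenerate, and in Cartesian coordinates
\begin{equation}\label{elliptic}
	\mathrm{Re}\big(\check g^{ab}\zeta_a\zeta_b\big)\geq c|\zeta|^2\qquad\text{for all }\zeta\in\R^{d+2},
\end{equation}
with $c>0$.
The Koszul formula defines the Levi-Civita connection of $\check g$ on the complexified tangent bundle.
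This gives the Ricci tensor and the elliptic operator $\Delta_{\check g}:=\tr_{\check g}\n^2$.
We also write $\Box_g:=\tr_g\n^2$.

\begin{lemma}\label{transfer}
We have $\Ric(\check g)=\lambda\check g$.
Moreover, let $k\in\mathbb Z$ and let $\varphi(r,x)$ be smooth for $r>0$.
Then $\Box_g(e^{kv}\varphi)=0$ for $r>0$ if and only if $\Delta_{\check g}\big(z^k\varphi(|z|^2,x)\big)=0$ for $z\neq0$.
\end{lemma}

\begin{proof}
For $z\neq0$, the closed forms $dz/z$, $dr$, $dx^i$ are a complex coframe. The dual frame
\[
	e_v=z\p_z-\bar z\p_{\bar z},\qquad e_r=z^{-1}\p_{\bar z},\qquad e_i=\p_i
\]
therefore commutes. Compare
\[
	dV=V\,dv,\quad dU=V^{-1}(dr-r\,dv)\qquad\text{with}\qquad dz=z\,\frac{dz}z,\quad d\bar z=z^{-1}\Big(dr-r\frac{dz}z\Big).
\]
It follows that $\check g(e_\mu,e_\nu)=g_{\mu\nu}(r,x)$.
The fields $e_v,e_r,e_i$ act on functions $z^k\varphi(r,x)$ exactly as $\p_v,\p_r,\p_i$ act on $e^{kv}\varphi(r,x)$.
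In a commuting frame, the connection, the Ricci tensor and the Laplacian are given by the usual coordinate formulas.
This proves both claims for $z\neq0$.
The Einstein equation extends to $z=0$ by continuity.
\end{proof}

\subsection{Real wave coordinates}

\begin{lemma}\label{wavecoord}
There are adapted coordinates on $\{r\geq0\}$, smooth up to $\Hor$, such that
\[
	\Box_gU=\Box_gV=\Box_gx^i=0 .
\]
\end{lemma}

\begin{proof}
Start from any adapted coordinates.
On the Euclidean ball of radius $\delta$ around the origin, consider the Dirichlet problem for $\Delta_{\check g}h=0$.
Rescale to the unit ball and let $\delta\to0$.
The operator $\delta^2\Delta_{\check g}$ converges in norm, as a map $C^{2,1/2}\to C^{0,1/2}$, to the real elliptic operator $\check g^{ab}(0)\p_a\p_b$.
By Schauder theory, the limit is an isomorphism on functions with zero boundary values.
For small $\delta$, the Dirichlet problem for $\Delta_{\check g}$ is therefore uniquely solvable.
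If the boundary values are those of a linear function $l$, which is annihilated by the limit operator, then $dh=dl+O(\delta)$.
The solution is smooth in the interior by elliptic regularity.

Let $h_+$, $h_-$ and $h^i$ be the solutions with boundary values $z$, $\bar z$ and $x^i$.
The rotations $z\mapsto e^{i\theta}z$ preserve $\check g$ and the ball. By uniqueness,
\[
	h_\pm(e^{i\theta}z,x)=e^{\pm i\theta}h_\pm(z,x),\qquad h^i(e^{i\theta}z,x)=h^i(z,x).
\]
The Kruskal coefficients are real.
Hence the reflection $z\mapsto\bar z$ pulls $\check g$ back to its complex conjugate, and the map $h\mapsto\overline{h(\bar z,x)}$ preserves $\check g$-harmonic functions.
This map fixes $z$, $\bar z$ and $x^i$.
By uniqueness, it fixes $h_\pm$ and $h^i$, so these functions are real for real $z$.

For real $z$, the functions $h_\pm$ are odd and the $h^i$ are even.
By Whitney's theorem \cite{Whi}, a smooth function of $(t,x)$ which is even in $t$ is a smooth function of $(t^2,x)$.
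We conclude that
\[
	h_+=z\,\phi_+(|z|^2,x),\qquad h_-=\bar z\,\phi_-(|z|^2,x),\qquad h^i=X^i(|z|^2,x),
\]
where $\phi_\pm$ and $X^i$ are \emph{real} and smooth up to $r=0$.
At the origin, $\phi_\pm=1+O(\delta)$ and $\p_jX^i=\delta^i_j+O(\delta)$.
For small $\delta$, the functions
\[
	v':=v+\log\phi_+,\qquad r':=r\,\phi_+\phi_-,\qquad x':=X-X(0)
\]
are thus adapted coordinates near $y=0$.
Their Kruskal coordinates are $V'=e^v\phi_+$ and $U'=e^{-v}r\phi_-$.
Since $h_-=z^{-1}r\phi_-$, Lemma \ref{transfer} shows that $V'$, $U'$ and $x'$ solve the wave equation.
\end{proof}

\subsection{Crossing the horizon}

\begin{proof}[Proof of Theorem \ref{main1}]
Use the coordinates of Lemma \ref{wavecoord}, and form the Wick rotation \eqref{wick} anew in these coordinates.
By Lemma \ref{transfer} and continuity, the functions $z$, $\bar z$ and $x^i$ are $\check g$-harmonic.
So are the Cartesian coordinates $\mathrm{Re}\,z$, $\mathrm{Im}\,z$ and $x^i$.
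In other words, $\check g^{ab}\Gamma(\check g)^c_{ab}=0$, and the Einstein equation takes the form
\[
	\check g^{ab}\p_a\p_b\check g_{ce}=Q_{ce}(\check g,\p\check g),
\]
where $Q$ is a polynomial in $\check g$, $\check g^{-1}$ and $\p\check g$.

View this as a real system for the real and imaginary parts of $\check g$.
It depends analytically on the unknowns and their derivatives.
Its principal symbol is multiplication by the complex number $\check g^{ab}\zeta_a\zeta_b$, which is invertible for real $\zeta\neq0$ by \eqref{elliptic}.
By Morrey's theorem \cite{Mor}, smooth solutions of analytic non-linear elliptic systems are analytic.
Hence $\check g$ is analytic near the origin.

Restrict the components of \eqref{wick} to real $z=t$.
We see that $A$, $t^2B$, $t^2C$, $tD_i$, $tE_i$ and $\gamma_{ij}$, evaluated at $(t^2,x)$, are analytic in $(t,x)$.
After division by the powers of $t$, they are still analytic, and they are even in $t$.
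So the Kruskal coefficients, and with them the $g_{\mu\nu}$, are given for $r\geq0$ by convergent power series in $(r,x)$.
This proves the theorem if $\Hor=\p M$.

Now let $\Hor$ lie in the interior.
Extend $\phi_\pm$ and $X$ smoothly to $r<0$, so that our coordinates are adapted on both sides.
The power series define an analytic metric $\hat g$ on a full neighbourhood of $y=0$.
It equals $g$ for $r\geq0$, so it is Einstein by analytic continuation.
Since $g$ is smooth across $\Hor$, the difference $g-\hat g$ is flat.
Lemma \ref{uniqueness} gives $\Phi=\mathrm{id}+u(y)$ on $\{r\leq0\}$, with $u$ flat and $\Phi^*\hat g=g$.
Extend $u$ by zero to $r>0$.
Then $\Phi$ is a smooth diffeomorphism near $y=0$ which preserves $\p_v$ and fixes $\Hor$, and $\Phi^*\hat g=g$ on both sides.
The components of $\Phi$ are the required coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $W$ be the Killing field and let $p\in\mathcal S$.
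Along $\mathcal S$, the endomorphism $\n W$ is skew, parallel and non-zero, and it annihilates $T\mathcal S$.
It is therefore a constant non-zero multiple of the boost generator of the normal planes.

Let $x$ be normal coordinates of $\mathcal S$ at $p$.
Choose lightlike normals $L,\underline L$ at $p$ with $g(L,\underline L)=1$, and transport them along the radial geodesics of $\mathcal S$ with the normal connection.
We use the Fermi coordinates
\[
	(U,V,x)\mapsto\exp_x(U\underline L+VL)
\]
on a small cube.
After scaling $W$, we have $W=V\p_V-U\p_U$.
The set $\{U=0,\,V>0\}$ is a Killing horizon with $\kappa=1$, and $(v,r,x)=(\log V,UV,x)$ are adapted coordinates on $\{V>0\}$.

By Theorem \ref{main1}, there are other adapted coordinates in which the Kruskal coefficients are analytic.
Formula \eqref{kruskal} with these coefficients defines an analytic metric $\hat g$ on a full neighbourhood of the origin.
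Any change of adapted coordinates has the form $(v+\phi(y),r\psi(y),X(y))$ with $\psi>0$.
In Kruskal coordinates it reads
\[
	(U,V,x)\mapsto\big(U\psi e^{-\phi},\,Ve^{\phi},\,X\big),
\]
with $\phi,\psi,X$ evaluated at $(UV,x)$.
This is a diffeomorphism near the origin.
By invariance under $W$ and continuity, it is an isometry from $g$ to $\hat g$ on $\{V\geq0\}$.
On this half-space, it therefore carries our Fermi coordinates to Fermi coordinates of $\hat g$ along $\{U=V=0\}$, and the latter are analytic.
So the components of $g$ in Fermi coordinates equal their Taylor series at $p$ on $\{V\geq0\}$, close to $p$.

Replacing $(U,V)$ by $(-U,-V)$, and $(U,V,W)$ by $(V,U,-W)$, gives the same conclusion on the other half-spaces.
They cover a neighbourhood of $p$.
\end{proof}

\section{Proof of the characterisation of stationary data}\label{sec:last}

For Theorem \ref{main4}, it remains to see that analytic data give a convergent series.
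We use the classical method of majorants.

\begin{lemma}\label{convergence}
If $g_{(0)}$ and $g_{(1)}$ are analytic in $x$, then the series in Lemma \ref{formal} converges near the origin to an analytic Einstein metric.
\end{lemma}

\begin{proof}
Choose a complex polydisc of radius at most $1$ on which $g_{(0)}$, its inverse and the coefficients of $g_{(1)}$ are holomorphic and bounded.
By the recursion, all $g_{(p)}$ have holomorphic coefficients there.
Let $\delta(x)$ be the distance to the boundary in the maximum norm.
For a tensor whose components are homogeneous polynomials in $(U,V)$, let $|\cdot|_q$ be the sum of $\sup\delta^{2q}|f|$ over all coefficients $f$.
Cauchy's estimate gives Nagumo's inequality
\[
	\sup\delta^{l+1}|\p_if|\leq e(l+1)\sup\delta^l|f| .
\]

For a series $T=\sum_qT_{(q)}$ and $j\in\{0,1,2\}$, put $[T]_j:=\sum_q|T_{(q)}|_{q+j}\,\tau^{q+j}$.
Write $\ll$ for coefficientwise inequality of series in $\tau$.
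Then $[T\otimes T']_{j+j'}\ll[T]_j[T']_{j'}$. Define
\[
	Y:=\sum_{p\geq1}p^2\,|g_{(p)}|_p\,\tau^p,
\]
and let $\p_\perp$ stand for $\p_U$ or $\p_V$.
The Neumann series and Nagumo's inequality give
\begin{gather*}
	[g^{-1}-g_{(0)}^{-1}]_0\ll\frac{cY}{1-cY},\qquad [\p_\perp g]_1+[\p_\perp^2g]_2\ll cY,\\
	[\p_xg]_1\ll c\tau(1+Y),\qquad [\p_\perp\p_xg]_2+[\p_x^2g]_2+[g]_2\ll c(\tau+\tau^2)(1+Y).
\end{gather*}
By \eqref{P}, we have $p^2|g_{(p)}|_p\leq c\,|Pg_{(p)}|_p$ for $p\geq2$. Thus $Y\ll c\tau+c[Pg]_2$.
The equation $\mathcal R=0$ expresses $Pg$ as a sum of contractions of
\[
	(g^{-1}-g_{(0)}^{-1})\,\p_\perp^2g,\qquad g^{-1}\p_\perp\p_xg,\qquad g^{-1}\p_x^2g,\qquad g^{-1}g^{-1}\p g\,\p g,\qquad\lambda g .
\]
After enlarging $c$, we obtain
\[
	Y\ll\Psi(\tau,Y):=c\,\frac{(\tau+\tau^2)(1+Y)^2+Y^2}{(1-cY)^2}.
\]
The coefficient of $\tau^p$ on the right involves only the coefficients of $Y$ of order less than $p$.
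By induction, all coefficients of $Y$ are finite, and $Y\ll\bar Y$, where $\bar Y$ is the formal solution of $\bar Y=\Psi(\tau,\bar Y)$ with $\bar Y(0)=0$.
Since $\Psi(0,0)=\p_Y\Psi(0,0)=0$, the analytic implicit function theorem shows that $\bar Y$ converges.
Hence $\sum_pg_{(p)}$ converges uniformly for $x$ in a smaller polydisc and small complex $U,V$.
The sum is analytic, and it is Einstein since the Taylor series of $\mathcal R$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Clearly (b) implies (a), and (a) implies (c) by Theorem \ref{main1}.

Assume (c). Killing fields of analytic metrics are analytic, so $\Hor$ is covered by analytic charts $(v,x)$ with $W=\p_v$.
In each of them, Lemma \ref{convergence} gives convergent series $B,D_i,\gamma_{ij}$ in $(r,x)$.
This yields local two-sided realisations, and by restriction stationary ones.

Now take any stationary or two-sided realisation.
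It is analytic near each point of $\Hor$ by Theorem \ref{main1}.
The analytic structure which it induces on $\Hor$ agrees with the one in (c), since $\sigma$ is analytic in both.
The Gaussian null coordinates based on $(v,x)$ are therefore analytic, and in these coordinates the metric is the sum of the series in Lemma \ref{formal}.
This proves local uniqueness.
Lemma \ref{gluing} now gives (b) and the uniqueness statements.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The two metrics agree to all orders along $\Hor$, so they are two-sided realisations of the same data.
By Theorem \ref{main4}, they are equivalent.
The equivalence is the identity in the collars of Lemma \ref{gluing}, and these collars coincide on the side where $\tilde g=g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
We first note that a compact non-degenerate Killing horizon is a Cauchy horizon.
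Take any smooth Lorentzian extension of its dynamical side, and restrict it to a small collar $(-\epsilon,\epsilon)\times\Hor$ as in Lemma \ref{gluing}.
By \eqref{upper}, $\mathrm{grad}(\rho)$ is timelike for $\rho<0$, and it equals $W$ on $\Hor$.
Declare it to be future directed.
Then $\rho$ decreases strictly along future directed causal curves in $\{\rho<0\}$.
On compact slabs, it does so at a rate bounded below in terms of a Riemannian arc length.
Hence $\Sigma:=\{\rho=-\epsilon/2\}$ is acausal and is a Cauchy hypersurface of $\{\rho<0\}$.
A causal curve from $\{\rho\geq0\}$ to $\Sigma$ must meet $\Hor$.
From there it can instead be continued along a generator, which never leaves $\Hor$.
So the domain of dependence of $\Sigma$ is $\{\rho<0\}$, and $\Hor$ is its past Cauchy horizon.

(i) By the theorem of Petersen quoted in the introduction, Assumption \ref{as} holds.
Theorem \ref{main1} gives analyticity.
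The field $W|_\Hor$ is determined by the metric.
Indeed, if $fW$ also has surface gravity $1$, then $\p_Wf+f=1$, and evaluating at the extrema of $f$ gives $f=1$.
The data are thus an invariant of the germ.
The correspondence now follows from Theorem \ref{main4} and the first paragraph.

(ii) The dynamical realisation exists by Theorem \ref{main3}.
It is smooth up to the boundary, so it has smooth Lorentzian extensions, and the first paragraph applies to each of them.
If one of them were Ricci flat near $\Hor$, then $\sigma$ would be analytic by (i).
\end{proof}

\end{document}
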